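\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Def}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\intd}{\,\mathrm{d}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ex}{\operatorname{Ex}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1}\par\nopagebreak\noindent\ignorespaces}

\title{Rigidity of twins and branching microstructures in geometrically nonlinear elasticity}
\author{Claude}
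\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We analyze the frame-indifferent energy
\[
\E_{\delta,\eta}(y,\chi):=\delta^{-2}\int_{B_1}\dist^2\Big(Dy,\,SO(3)\sum_{i=0}^3\chi_iU_i\Big)\intd x+\eta\sum_{i=0}^3|D\chi_i|(B_1)
\]
of a cubic-to-tetragonal transformation. Here $y$ is the deformation, $\chi$ is the partition into austenite and three martensite variants, and $\delta$ is the size of the transformation strain.

For all $\delta$ below a universal constant and all $\eta\le1$, we bound the local distance of $(y,\chi)$ to a stress-free simple laminate by $\E_{\delta,\eta}/\Phi$ with an explicit threshold $\Phi$. The interfacial area may be arbitrarily large. The threshold is of order $\eta^{2/3}$ for $\eta\ge\delta^9$, of order $(\eta/\delta)^{3/4}$ for $\delta^{13}\le\eta\le\delta^9$, and of order $\eta\exp(c_\delta|\log\eta|^{1/2})$ for fixed $\delta$. In the first two ranges we prove that it is optimal. Thus the rigidity which Capella and Otto found in the geometrically linear theory persists in nonlinear elasticity down to $\eta\sim\delta^9$, and this exponent is sharp. Simon's classification of branching microstructures carries over to the small-strain limit of the nonlinear model, and for small strains Kirchheim's rigidity theorem becomes quantitative.
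\end{abstract}

\section{Introduction}

Below its transition temperature, a shape memory alloy passes from the cubic \emph{austenite} to several \emph{martensite} variants of lower symmetry. The resulting microstructures are very regular. The variants alternate in \emph{twins}, that is, in flat layers with one of finitely many normals, and the twins refine, or \emph{branch}, where they meet austenite or another twin.

In the geometrically linear theory of the cubic-to-tetragonal transformation this regularity has an ansatz-free explanation. However, that theory only approximates a frame-indifferent one, and the latter has many stress-free states which look nothing like twins. The linearization thus removes the very competitors that could spoil the conclusion. In this paper we ask how much rigidity interfacial energy restores to the nonlinear model, and for which parameters the linear theory predicts the right amount.

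\subsection{Earlier work}

\subsubsection{Modeling}
In the theory of Ball and James \cite{BJ87,BJ92}, the elastic energy vanishes on finitely many wells $SO(3)U_i$. Bhattacharya \cite{Bha93} compares it with the geometrically linear theory, and Schmidt \cite{Sch08} justifies the linearization by $\Gamma$-convergence in the absence of interfacial energy. Kohn and M\"uller \cite{KM94} showed in a scalar model that an interfacial energy of strength $\eta$ leads to branching, at a cost of order $\eta^{2/3}$.

\subsubsection{Rigidity in the linear and in the nonlinear theory}
Dolzmann and M\"uller \cite{DM95} proved that stress-free states of the linearized cubic-to-tetragonal model are locally simple laminates. Capella and Otto \cite{CO09,CO12} showed that states with energy $E\ll\eta^{2/3}$ are close to a simple laminate or to austenite, with an error given by a fractional power of $\eta^{-2/3}E$. Simon \cite{Sim17} classified the limits of martensitic sequences with energy $O(\eta^{2/3})$ and deduced that macroscopic interfaces have the predicted orientations; see also \cite{Sim18}.

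In the nonlinear theory, convex integration yields stress-free states which are not laminates. This is due to M\"uller and \v Sver\'ak \cite{MS99} for two wells and to Conti, Dolzmann and Kirchheim \cite{CDK07} for the tetragonal wells. Such states are excluded if the phases have finite perimeter, by results of Dolzmann and M\"uller \cite{DM95} and of Kirchheim \cite{Kir98}, respectively. These theorems concern exactly stress-free states. The quantitative estimates of Lorent \cite{Lor05}, Conti and Schweizer \cite{CS06}, Chermisi and Conti \cite{CC10} and Jerrard and Lorent \cite{JL13} assume small interfacial area and compare the deformation with a single affine map. We know of no earlier estimate for the nonlinear cubic-to-tetragonal model which compares it with a fine twin.

\subsubsection{Some related problems}
Chan and Conti \cite{ChC15} determined the energy scaling of planar nonlinear two-well problems for certain affine boundary data. For boundary value problems in the linear theory see R\"uland and Tribuzio \cite{RT23} and Conti and Misiats \cite{CM26}. Davoli and Friedrich \cite{DF25} linearize a two-well model in a regime of bounded interfacial area. Della Porta and R\"uland \cite{DPR20} construct planar convex integration solutions with some fractional regularity. Finally, a nonlinear effect which survives at small strain $\delta$ was found by Conti, Lenz, L\"uthen, Rumpf and Zwicknagl \cite{CLLRZ} and by Conti and Zwicknagl \cite{CZ23}: martensite needles of thickness $h$ taper over a length $h/\delta$. This length reappears in our construction.

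\subsection{Definition of the energy}

The linearized transformation strains are
\[
e_0:=0,\quad e_1:=\operatorname{diag}(-2,1,1),\quad e_2:=\operatorname{diag}(1,-2,1),\quad e_3:=\operatorname{diag}(1,1,-2),
\]
and for $\delta>0$ we use the volume-preserving stretches $U_i:=\exp(\delta e_i)$. A \emph{partition} is a measurable map $\chi=(\chi_0,\dots,\chi_3)$ with values in $\{0,1\}^4$ and $\sum_i\chi_i=1$. A \emph{configuration} on a ball $B\subset\R^3$ consists of $y\in W^{1,2}(B;\R^3)$ and a partition $\chi$ of bounded variation. Throughout we write
\begin{equation}\label{eq:g}
U_\chi:=\sum_{i=0}^3\chi_iU_i,\qquad g:=\delta^{-1}\dist(Dy,SO(3)U_\chi),\qquad |D\chi|:=\sum_{i=0}^3|D\chi_i|.
\end{equation}
The energy of a configuration on the unit ball is
\[
\E_{\delta,\eta}(y,\chi):=\int_{B_1}g^2\intd x+\eta|D\chi|(B_1).
\]
For $y=\mathrm{id}+\delta u$, the formal limit of $\eta^{-2/3}\E_{\delta,\eta}$ as $\delta\to0$ is the functional of \cite{CO12,Sim17}. The parameter $\eta$ is a material length divided by the size of the specimen.

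Our proofs apply equally if each $e_i$ is replaced by $-e_i$. In the absence of austenite, the two cases cover all weakly tetragonal wells up to a dilation.

\subsubsection{Stress-free laminates}
The twin normals are
\[
\nu_1^\pm:=\tfrac1{\sqrt2}(0,1,\pm1),\qquad \nu_2^\pm:=\tfrac1{\sqrt2}(\pm1,0,1),\qquad \nu_3^\pm:=\tfrac1{\sqrt2}(1,\pm1,0).
\]
We set $N_k:=\{\nu_k^+,\nu_k^-\}$ and $N:=N_1\cup N_2\cup N_3$.

\begin{Def}
A partition $\bar\chi$ of $\R^3$ is \emph{simple} if $\bar\chi_0\equiv1$, or if there are $k\in\{1,2,3\}$ and $\nu\in N_k$ such that $\bar\chi_0\equiv\bar\chi_k\equiv0$ and $\bar\chi$ only depends on $x\cdot\nu$. A \emph{stress-free laminate} is a pair $(\bar y,\bar\chi)$ in which $\bar\chi$ is simple, $\bar y$ is Lipschitz, and $D\bar y\in SO(3)U_{\bar\chi}$ is constant on each phase. The \emph{excess} of a partition $\chi$ in a ball $B$ is
\[
\Ex(B):=\min\big\{|\{\chi\ne\bar\chi\}\cap B|:\ \bar\chi\text{ simple}\big\}.
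\]
\end{Def}

Pure phases count as simple. The minimum is attained, as one sees by choosing the more frequent of the two admissible variants on each plane normal to $\nu$.

\subsection{The contributions of the paper}

Our main result, Theorem \ref{thm:main}, bounds the distance to stress-free laminates linearly in terms of the energy. It holds for each fixed small $\delta$ and all $\eta\le1$. Theorem \ref{thm:sharp} shows that the resulting energy threshold is optimal for $\eta\ge\delta^{13}$. Together, they locate the point where the linear theory stops predicting the cost of leaving the class of laminates: it is $\eta\sim\delta^9$. Theorem \ref{thm:limit} transfers Simon's description of branching microstructures to the nonlinear model.

The range $\eta\ge\delta^9$ is much larger than a Taylor expansion suggests. Linearization changes the rescaled strain by $O(\delta)$, whereas the elastic strain of a branched twin is $O(\eta^{1/3})$. Treating the nonlinearity as a perturbation therefore requires $\eta\gtrsim\delta^3$. For $\delta=0.05$, and ignoring constants, this is the difference between specimens of $10^4$ and of $10^{11}$ material lengths.

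The proof has three ingredients. The first is a conservation law along the space diagonals of the cubic cell, which holds exactly for nonlinear twins and for their mollifications. For a general mollified deformation, the nonlinear part of its defect is bounded by the excess \emph{at the scale of mollification}. The second is a combinatorial rigidity statement with a linear error. The linearity allows the third, an induction over scales which gains a factor $\delta$ in each step.

Section \ref{sec:main} contains the statements. In Section \ref{sec:outline} we deduce the main theorem from a few auxiliary results and explain them. The remaining proofs are in Section \ref{sec:proofs}.

\section{The main rigidity theorem}\label{sec:main}

For $\eta>0$ and $0<\kappa\le\frac12$ let
\[
\Phi(\eta,\kappa):=\min_{k=0,1,2,\dots}\ \eta^{\frac{k+2}{k+3}}\,\kappa^{-\frac{k(k+5)}{2(k+3)}}
=\min\big\{\eta^{\frac23},\ \eta^{\frac34}\kappa^{-\frac34},\ \eta^{\frac45}\kappa^{-\frac75},\ \dots\big\}.
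\]

\begin{thm}\label{thm:main}
There exist universal constants $r,\delta_0\in(0,1)$ and $C,M\ge1$ with $M\delta_0\le\frac12$ and the following property. Let $0<\delta\le\delta_0$ and $0<\eta\le1$. For every configuration $(y,\chi)$ on $B_1$ there is a stress-free laminate $(\bar y,\bar\chi)$ such that
\begin{equation}\label{eq:main}
|\{\chi\ne\bar\chi\}\cap B_r|+\delta^{-2}\int_{B_r}|Dy-D\bar y|^2\intd x\le C\,\frac{\E_{\delta,\eta}(y,\chi)}{\Phi(\eta,M\delta)}.
\end{equation}
\end{thm}

The minimum defining $\Phi$ is attained at $k=0$ for $\eta\ge\kappa^9$, and at $k=1$ for $\kappa^{13}\le\eta\le\kappa^9$. Since $\Phi(M^{13}\eta,\kappa)\le M^{13}\Phi(\eta,\kappa)$, it follows that, up to universal constants,
\begin{equation}\label{eq:regimes}
\Phi(\eta,M\delta)\sim\begin{cases}\eta^{2/3}&\text{for }\delta^9\le\eta\le1,\\ (\eta/\delta)^{3/4}&\text{for }\delta^{13}\le\eta\le\delta^9.\end{cases}
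\end{equation}
In the first range \eqref{eq:main} is a nonlinear Capella--Otto theorem with a linear rate. In particular, the Kohn--M\"uller lower bound $\E_{\delta,\eta}\gtrsim\eta^{2/3}$ holds there whenever austenite and martensite both occupy a fixed fraction of $B_r$.

For general $\eta\le1$, optimizing in $k$ gives
\[
\Phi(\eta,\kappa)=\eta\exp\Big(\sqrt{2|\log\kappa||\log\eta|}+O(|\log\kappa|)\Big).
\]
Thus $\eta/\Phi\to0$ as $\eta\to0$ with $\delta$ fixed. For a stress-free configuration the right-hand side of \eqref{eq:main} vanishes in this limit, and we recover Kirchheim's theorem \cite{Kir98} for $\delta\le\delta_0$.

\subsection{Optimality of the threshold}

\begin{thm}\label{thm:sharp}
For every $r\in(0,1)$ there are $c,C,\delta_1>0$ such that the following holds. If $0<\delta\le\delta_1$ and $\delta^{13}\le\eta\le1$, there is a configuration on $B_1$, with $y$ bi-Lipschitz and $\chi_0\equiv\chi_3\equiv0$, which satisfies
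\[
\Ex(B_r)\ge c\qquad\text{and}\qquad\E_{\delta,\eta}(y,\chi)\le C\min\big\{\eta^{2/3},(\eta/\delta)^{3/4}\big\}.
\]
\end{thm}

Hence \eqref{eq:regimes} is the scaling law for the least energy of a configuration at a small fixed distance from all laminates. For $\delta^{13}\le\eta\ll\delta^9$ this energy is $o(\eta^{2/3})$, so the conclusion of Capella and Otto is false in the nonlinear model.

We do not know whether $\Phi$ is optimal for $\eta\ll\delta^{13}$. Our examples involve two variants and do not decide at which point habit planes become cheaper than $\eta^{2/3}$.

\subsection{The limiting configurations}

Let $\K:=\bigcup_{1\le i<j\le3}\operatorname{conv}\{e_i,e_j\}$ and $e(u):=\sym Du$.

\begin{thm}\label{thm:limit}
Let $\delta_n,\eta_n\to0$ and let $(y_n,\chi_n)$ be configurations on $B_1$ for which the quotients $\E_{\delta_n,\eta_n}(y_n,\chi_n)/\Phi(\eta_n,M\delta_n)$ are bounded. Then there are $Q_n\in SO(3)$ and $b_n\in\R^3$ such that, along a subsequence,
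\[
\delta_n^{-1}(Q_n^Ty_n-\mathrm{id}-b_n)\rightharpoonup u\ \text{ in }W^{1,2},\qquad\chi_n\overset{*}{\rightharpoonup}\theta\ \text{ in }L^\infty.
\]
Almost everywhere we have $e(u)=\sum_i\theta_ie_i$, and either $\theta_0=1$, or $\theta_0=0$ and $e(u)\in\K$.

If $\theta_0\equiv0$, then on a ball of universal radius $u$ is a two-variant configuration, a planar second-order laminate, a planar checkerboard or a planar triple intersection in the sense of \cite{Sim17}.
\end{thm}

For $\eta_n\gtrsim\delta_n^9$ the hypothesis is the branching regime $\E_{\delta_n,\eta_n}=O(\eta_n^{2/3})$. The last assertion follows from the preceding ones by \cite[Theorem 2.1]{Sim17}, according to which every solution of $e(u)\in\K$ on $B_1$ has one of these four forms on a smaller ball. What is new is the derivation of the inclusion from the frame-indifferent energy.

\subsection{Some notation and tools}

We write $B_r(x)$ for open balls, $B_r:=B_r(0)$, and $E_1,E_2,E_3$ for the standard basis. The symbols $\lesssim$ and $O(\cdot)$ hide universal constants, and $\delta$ is always below a small universal constant. We fix a smooth radial mollifier $\rho\ge0$ of integral one, compactly supported in $B_1$, and set $\rho_\sigma:=\sigma^{-3}\rho(\cdot/\sigma)$. Finite differences are denoted by $\Delta_hf:=f(\cdot+h)-f$.

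\begin{remark}\label{rem:comb}
We orient the space diagonals as
\[
\D:=\{(1,1,1),\ (1,-1,-1),\ (-1,1,-1),\ (-1,-1,1)\}.
\]
They sum to zero, and any three form a basis. Each is orthogonal to one of the two normals in each $N_k$. Two different diagonals $d,d'$ agree in exactly one coordinate $i=i(d,d')$, the \emph{index} of the pair. They span a plane with normal in $N_i$, and $d\cdot ed'=2e_{ii}$ for every diagonal trace-free matrix $e$. There are exactly two pairs of each index, and they are complementary.
\end{remark}

We use the following known results for maps $v\in W^{1,2}(B_1;\R^3)$, as well as their rescaled versions.
\begin{enumerate}[(T1)]
\item Geometric rigidity \cite{FJM02}: there is $Q\in SO(3)$ with $\|Dv-Q\|_{L^2}\lesssim\|\dist(Dv,SO(3))\|_{L^2}$.
\item Rigidity with mixed growth \cite{CDM14}: if $\dist(Dv,SO(3))\le f_1+f_2$ with $f_1,f_2\ge0$, then $Dv=Q+A_1+A_2$ with $Q\in SO(3)$, $\|A_1\|_{L^2}\lesssim\|f_1\|_{L^2}$ and $\|A_2\|_{L^4}\lesssim\|f_2\|_{L^4}$.
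\item The Korn--Poincar\'e inequality \cite[Chapter II]{Tem85}: there are a skew-symmetric matrix $W$ and $b\in\R^3$ with $\|v-Wx-b\|_{L^1}\lesssim\|e(v)\|_{L^1}$.
\end{enumerate}

\section{Outline of the proof}\label{sec:outline}

We begin with the induction over scales, which shows what is needed from the subsections below.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:step} provides a universal $r_0\in(0,1)$ such that for all $0<\sigma\le\frac1{10}$
\begin{equation}\label{eq:step}
\Ex(B_{r_0})\lesssim\sigma|D\chi|(B_1)+\frac1{\sigma^2}\int_{B_1}g^2\intd x+\frac\delta\sigma\int_{B_{1/2}}\frac{\Ex(B_{5\sigma}(x))}{\sigma^3}\intd x.
\end{equation}
Fix $\delta$, and let $\Gamma(\eta)$ be the least constant such that $\Ex(B_{r_0})\le\Gamma(\eta)\eta^{-1}\E_{\delta,\eta}$ for all configurations. Since pure phases are simple, Poincar\'e's inequality gives $\Gamma\lesssim1$.

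Rescaling a ball $B_h(x)\subset B_1$ to unit size turns $\eta$ into $\eta/h$, and multiplies the energy and the excess in that ball by $h^{-3}$. Integrating over the centers we get
\begin{equation}\label{eq:scaling}
\int_{B_{1-h}}\frac{\Ex(B_{r_0h}(x))}{h^3}\intd x\lesssim\frac h\eta\,\Gamma\Big(\frac\eta h\Big)\E_{\delta,\eta}(y,\chi).
\end{equation}
We insert this into \eqref{eq:step} with $5\sigma=r_0h$. For a universal $C_1\ge1$ we obtain $\Gamma\le C_1$ and
\begin{equation}\label{eq:rec}
\Gamma(\eta)\le C_1\Big(h+\frac\eta{h^2}+\delta\,\Gamma\Big(\frac\eta h\Big)\Big)\qquad\text{for }0<h\le\tfrac12.
\end{equation}

Let $M:=2C_1$, $\kappa:=M\delta$ and
\[
H(\eta):=\frac\eta{\Phi(\eta,\kappa)}=\max_{k\ge0}\big(\eta\,\kappa^{k(k+5)/2}\big)^{\frac1{k+3}}.
\]
For $h:=H(\eta)$, the term $k=0$ gives $\eta\le h^3$. The term $k+1$ gives $\eta\kappa^{(k+1)(k+6)/2}\le h^{k+4}$, which is the same as $\kappa^{k+3}\frac\eta h\kappa^{k(k+5)/2}\le h^{k+3}$. Hence $\kappa H(\eta/h)\le h$.

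For $0<\eta_0<1$ let $S:=\sup_{[\eta_0,1]}\Gamma/H$, which is finite, and let $\eta\in[\eta_0,1]$. If $H(\eta)>\frac12$, then $\Gamma(\eta)\le2C_1H(\eta)$. Otherwise we use \eqref{eq:rec} with $h=H(\eta)$, noting that $\eta/h\in[\eta_0,1]$, and find
\[
\frac{\Gamma(\eta)}{H(\eta)}\le C_1\Big(2+\frac\delta\kappa S\Big)=2C_1+\frac S2.
\]
Thus $S\le4C_1$, and therefore
\begin{equation}\label{eq:Gamma}
\Gamma(\eta)\le\frac{4C_1\eta}{\Phi(\eta,M\delta)}\qquad\text{for all }0<\eta\le1.
\end{equation}
So $\Ex(B_{r_0})\lesssim\E_{\delta,\eta}/\Phi$. As $\Phi\le1$, estimate \eqref{eq:L2} of Lemma \ref{lem:comparison}, rescaled to $B_{r_0}$, now yields \eqref{eq:main} with $r=r_0/2$.
\end{proof}

The first two terms in \eqref{eq:rec} are those of the linear theory and give $\Gamma(\eta)\sim\eta^{1/3}$ for $h=\eta^{1/3}$. The third term is then $\delta\eta^{2/9}$, which is no larger precisely if $\eta\ge\delta^9$.

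\subsection{A conservation law along the space diagonals}

The linear theory rests on wave equations for the strain, whose characteristics are the space diagonals. We replace them by the statement that $(Dy)^{-T}d$ is constant in direction $d\in\D$. Cofactors and inextensible directions are classical tools for multi-well problems \cite{BJ92,CS06,CC10}. What matters here is that the identity survives mollification.

\begin{lemma}\label{lem:laminate}
Every simple partition $\bar\chi$ belongs to a stress-free laminate with $\bar y(0)=0$ and
\begin{equation}\label{eq:laminate}
D\bar y=U_j\big(I+t(x\cdot\nu)\,a\otimes\nu\big),\qquad\{a,\nu\}=N_k,\qquad|t|\lesssim\delta,
\end{equation}
for suitable $j$ and $k$. The field $\bar F:=\rho*D\bar y$ satisfies $\partial_d(\bar F^{-T}d)=0$ for all $d\in\D$.
\end{lemma}

We treat a general deformation by expanding around the nearest laminate. The terms linear in the difference have coefficients which depend roughly on $x\cdot\nu$. We need to bound them by the excess rather than by its square root. Korn's inequality fails in $L^1$, but the one-dimensional structure of the coefficients makes up for this.

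\begin{lemma}\label{lem:comparison}
Let $(y,\chi)$ be a configuration on $B_4$, let $X:=\Ex(B_4)$ and let $\eps:=\|g\|_{L^2(B_4)}$. Let $\bar\chi$ realize the excess, with $\bar y$ and $\nu$ as in \eqref{eq:laminate}. Then there are $Q\in SO(3)$ and $b\in\R^3$ such that $w:=Q^Ty-b-\bar y$ satisfies
\begin{align}
\int_{B_2}|Dw|^2\intd x&\lesssim\delta^2(X+\eps^2),\label{eq:L2}\\
\Big|\int_{B_2}\psi(x)\,c(x\cdot\nu)\,Dw\intd x\Big|&\lesssim\delta(X+\eps+\eps^2)\|\psi\|_{C^1}\|c\|_{L^\infty}\label{eq:weak}
\end{align}
for all $\psi\in C^1_c(B_2)$ and $c\in L^\infty(\R)$.
\end{lemma}

The next statement is the central estimate. Its proof compares the metric of the mollified map with the mollified metric, as Conti, De Lellis and Sz\'ekelyhidi \cite{CDS12} do for isometric embeddings. Their commutator estimate would give an error $\delta^2$ in \eqref{eq:conservation}. We gain the factor $X$ because the error vanishes on laminates.

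\begin{prop}\label{prop:conservation}
In the setting of Lemma \ref{lem:comparison} assume $\eps\le1$. Let $F:=\rho*Dy$ and $\theta:=\rho*\chi$. At the origin, $F$ is invertible and for all $d\in\D$ we have
\begin{gather}
|F^{-T}-F|\lesssim\delta,\qquad\Big|F^{-1}F^{-T}-I+2\delta\sum_i\theta_ie_i\Big|\lesssim\delta\eps+\delta^2,\label{eq:metric}\\
|\partial_d(F^{-T}d)|\lesssim\delta\eps+\delta^2X.\label{eq:conservation}
\end{gather}
\end{prop}

\subsection{Rigidity with a linear error}

Integrating \eqref{eq:conservation} around parallelograms leads to discrete wave equations for the phases, as in \cite{CO09,CO12}. Knowing that these hold outside a set of measure $\lambda$ would not suffice. Two crossing plates of thickness $\lambda^{1/2}$ violate them only on a set of measure $O(\lambda)$, and yet have excess $\lambda^{1/2}$.

We therefore retain two more pieces of information. The exceptional sets for the mollified phases are unions of lines, and the mollified phases remain volume fractions even where they approximate $\chi$ badly. If good lines ran along both plates, they would force an impossible volume fraction at their intersection.

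\begin{prop}\label{prop:comb}
There is a universal $r>0$ with the following property. Let $\chi$ be a partition of $B_1$ and let $m_1,m_2,m_3:B_1\to[-2,1]$. Let $Z$ and $G_d$, $d\in\D$, be Borel subsets of $B_1$ whose complements in $B_1$ have measure at most $\lambda$. Assume that
\begin{enumerate}[(i)]
\item $G_d$ is a union of chords of $B_1$ parallel to $d$;
\item $|m_i-(1-\chi_0-3\chi_i)|\le\frac1{10}$ on $Z$ for $i=1,2,3$;
\item $|\Delta_{sd}\Delta_{td'}m_i(x)|\le\frac1{10}$ whenever $d\ne d'$, $i=i(d,d')$ and all four points involved lie in $G_d\cap G_{d'}$.
\end{enumerate}
Then $\Ex(B_r)\lesssim\lambda$.
\end{prop}

The two propositions combine to give the inductive step.

\begin{prop}\label{prop:step}
There is a universal $r_0\in(0,1)$ such that \eqref{eq:step} holds for every configuration on $B_1$ and every $0<\sigma\le\frac1{10}$.
\end{prop}

\subsection{Ending a twin in a thin layer}\label{subsec:layer}

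The examples for Theorem \ref{thm:sharp} are planar, and it is convenient to construct the inverse deformation $\Theta=(\xi,\zeta):\R^2\to\R^2$. Define the angle $\phi\sim\delta$ by $\sin\phi=\tanh3\delta$, and let $n^\perp:=(-n_2,n_1)$. As we check in Subsection \ref{subsec:constr}, the variants $1$ and $2$ correspond to the cases $s=\pm1$ of
\begin{equation}\label{eq:wells}
\nabla\xi=n,\qquad\nabla\zeta=\cos\phi\,n^\perp+s\sin\phi\,n,\qquad|n|=1.
\end{equation}
Averages of twins have the same form with $s\sin\phi$ replaced by a number $|\gamma|\le\sin\phi$. They are realized by the branching construction of Kohn and M\"uller \cite{KM94}, which we need in the following form.

\begin{lemma}\label{lem:KM}
Let $P\subset\R^2$ be a convex polygon of diameter at most $\ell$. Let $|n|=1$, $|\gamma|\le\sin\phi$ and $0<\eta\le\ell$. There are a Lipschitz function $\psi$ vanishing on $\partial P$ with $|\nabla\psi|\lesssim\delta$, and $s:P\to\{\pm1\}$, such that
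\[
\delta^{-2}\int_P|\nabla\psi+(\gamma-s\sin\phi)n|^2\intd z+\eta|Ds|(P)+\eta\ell\lesssim\eta^{2/3}\ell^{4/3}.
\]
\end{lemma}

For averaged twins, $\xi$ solves the eikonal equation and $\zeta$ is proportional to arclength on its level lines. These are the kinematics of the fiber-reinforced materials of Pipkin and Rogers \cite{PR71}. Unlike its linearization, the eikonal equation allows a zigzag of period $h$ and slope $\delta$ to disappear within a distance $h/\delta$. We use this to end a twin along a diagonal line.

\begin{lemma}\label{lem:layer}
Let $h>0$ and $L:=10h/\phi$. There is a Lipschitz map $\Theta=(\xi,\zeta)$ on $\{z_2\ge z_1\}$ with $|D\Theta-I|\lesssim\delta$ and the following properties.
\begin{enumerate}[(i)]
\item $\Theta(z)=z$ on $\{z_2=z_1\}$.
\item On $\{z_2-z_1>6L\}$ the function $\zeta-z_2$ is constant and \eqref{eq:wells} holds. There $s$ is an $h$-periodic function of $\zeta$ with two jumps per period and mean $O(\delta)$.
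\item The strip $\{0<z_2-z_1<6L\}$ is divided into convex polygons of diameter $\lesssim h$, of which $O(1)$ meet any disc of radius $h$. On each of them there are constants $|n|=1$ and $|\gamma|\le\sin\phi$ with $\nabla\xi=n$ and $|\nabla\zeta-\cos\phi\,n^\perp-\gamma n|\lesssim\delta^4$.
\end{enumerate}
\end{lemma}

The coarse twin costs $\eta/h$. Filling the polygons with secondary twins costs $\frac h\delta(\eta/h)^{2/3}$. Balancing these two terms gives $(\eta/\delta)^{3/4}$.

\section{Proofs}\label{sec:proofs}

\subsection{The conservation law}

\begin{proof}[Proof of Lemma \ref{lem:laminate}]
For austenite take $j=0$ and $t=0$. Otherwise we may assume $k=3$ by symmetry. In the orthonormal basis $(a,\nu)$, the restrictions of $U_1^2$ and $U_2^2$ to $E_3^\perp$ are
\begin{equation}\label{eq:planar}
\mu^2\begin{pmatrix}1&\mp\tanh3\delta\\ \mp\tanh3\delta&1\end{pmatrix},\qquad\mu^2:=\tfrac12(e^{-4\delta}+e^{2\delta}),
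\end{equation}
and $U_1E_3=U_2E_3$. Hence $T:=I+2\tanh(3\delta)\,a\otimes\nu$ satisfies $T^TU_1^2T=U_2^2$, so $U_1T\in SO(3)U_2$. We take $j=1$ and $t=2\tanh(3\delta)\bar\chi_2$.

The field $\bar F$ is again of the form \eqref{eq:laminate}, with a smooth function $\bar t$. Since $a\cdot\nu=0$, we have $\bar F^{-T}=U_j^{-1}(I-\bar t\,\nu\otimes a)$. Therefore
\[
\partial_d(\bar F^{-T}d)=-\bar t'\,(\nu\cdot d)(a\cdot d)\,U_j^{-1}\nu,
\]
which vanishes by Remark \ref{rem:comb}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:comparison}]
Let $m:=X+\eps+\eps^2$.

\step{Step 1: Apply geometric rigidity relative to the laminate.}
As $|D\bar y-I|\lesssim\delta$, the map $\bar y$ is bi-Lipschitz on $\R^3$ and $\bar y(B_2)\subset B_3\subset\bar y(B_4)$. On $B_3$ the map $\tilde y:=y\circ\bar y^{-1}$ satisfies
\[
\dist(D\tilde y,SO(3))\lesssim\delta\,\big(g+1_{\{\chi\ne\bar\chi\}}\big)\circ\bar y^{-1}.
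\]
Let $Q$ minimize $\int\rho|D\tilde y-Q|^2$ over $SO(3)$, and let $v:=Q^T\tilde y-\mathrm{id}$. By the triangle inequality (T1) holds with this $Q$, so $\|Dv\|_{L^2(B_3)}^2\lesssim\delta^2(X+\eps^2)$. By minimality, $\int\rho\,Dv$ is symmetric.

The pointwise bound $|e(v)|\lesssim\dist(D\tilde y,SO(3))+|Dv|^2$ gives $\|e(v)\|_{L^1(B_3)}\lesssim\delta m$. Take $W$ and $b$ from (T3). Then $W$ is the skew-symmetric part of
\[
\int\rho\,(W-Dv)\intd x=\int(v-Wx-b)\otimes\nabla\rho\intd x.
\]
Thus $|W|\lesssim\delta m$ and $\|v-b\|_{L^1(B_3)}\lesssim\delta m$. Since $w=v\circ\bar y-b$, we obtain \eqref{eq:L2}. Moreover, $A:=D\bar y^TDw$ has symmetric part $D\bar y^T(e(v)\circ\bar y)D\bar y$, so
\begin{equation}\label{eq:L1}
\|w\|_{L^1(B_2)}+\|\sym A\|_{L^1(B_2)}\lesssim\delta m.
\end{equation}

\step{Step 2: Prove \eqref{eq:weak}.}
Call a field \emph{controlled} if it satisfies \eqref{eq:weak} in place of $Dw$. This property is preserved under multiplication by universally bounded functions of $x\cdot\nu$, such as $D\bar y^T$ and its inverse. By \eqref{eq:L1}, $\sym A$ is controlled. For a unit vector $\tau\perp\nu$, integration by parts and \eqref{eq:L1} show that $\partial_\tau w$, and hence $A\tau$, is controlled. Finally
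\[
\nu\cdot A\nu=\nu\cdot(\sym A)\nu,\qquad\tau\cdot A\nu=2\tau\cdot(\sym A)\nu-\nu\cdot A\tau.
\]
So all of $A$ is controlled, and so is $Dw=D\bar y^{-T}A$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:conservation}]
The assertions are invariant under rigid motions, so we may assume $y=\bar y+w$. Let $m:=X+\eps\lesssim1$. At the origin, \eqref{eq:laminate} and \eqref{eq:weak} with $c\equiv1$ give
\begin{equation}\label{eq:FFbar}
|\bar F-I|+|D\bar F|\lesssim\delta,\qquad|F-\bar F|+|DF-D\bar F|\lesssim\delta m.
\end{equation}
This proves invertibility and the first part of \eqref{eq:metric}. By \eqref{eq:g} we have
\begin{equation}\label{eq:CG}
|Dy^TDy-U_\chi^2|\lesssim\delta g+\delta^2g^2.
\end{equation}
Furthermore, by \eqref{eq:L2},
\[
\rho*(Dy^TDy)-F^TF=\rho*\big((Dy-I)^T(Dy-I)\big)-(F-I)^T(F-I)=O(\delta^2).
\]
Hence $F^TF=I+2\delta\sum_i\theta_ie_i+O(\delta\eps+\delta^2)$, and inverting gives the second part.

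Since $F$ is a gradient, $\partial_dF\,E_j=\partial_j(Fd)$. Differentiating $F^TF^{-T}=I$ we thus find
\begin{align*}
-E_j\cdot F^T\partial_d(F^{-T}d)&=\partial_j(Fd)\cdot F^{-T}d\\
&=\tfrac12\partial_j\rho*|\partial_dy|^2-\tfrac12\partial_j\rho*|\partial_dy-d|^2+\partial_j(Fd)\cdot(F^{-T}-I)d.
\end{align*}
For $\bar y$ in place of $y$ this expression vanishes, by Lemma \ref{lem:laminate}. It therefore suffices to compare each of the three terms with its counterpart for $\bar y$.

For the first term, note that $|U_id|^2=e^{-4\delta}+2e^{2\delta}$ is the same for $i=1,2,3$, and differs from $|U_0d|^2=3$ by $O(\delta^2)$. By \eqref{eq:CG},
\[
\big||\partial_dy|^2-|\partial_d\bar y|^2\big|\lesssim\delta g+\delta^2g^2+\delta^21_{\{\chi\ne\bar\chi\}},
\]
which contributes $O(\delta\eps+\delta^2X)$. For the second term we write
\[
|\partial_dy-d|^2-|\partial_d\bar y-d|^2=2(\partial_d\bar y-d)\cdot\partial_dw+|\partial_dw|^2.
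\]
Here $\partial_d\bar y-d$ is a function of $x\cdot\nu$ of size $O(\delta)$. By \eqref{eq:weak} and \eqref{eq:L2} the contribution is $O(\delta^2m)$. The third term is a product of two factors, each of which is $O(\delta)$ and differs from its counterpart by $O(\delta m)$, see \eqref{eq:FFbar}. It also contributes $O(\delta^2m)$, and \eqref{eq:conservation} follows.
\end{proof}

\subsection{Rigidity with a linear error}

\begin{proof}[Proof of Proposition \ref{prop:comb}]
For functions which may depend on some shifts, we write $f\approx f'$ if there is a universal $\varrho>0$ such that $\|f-f'\|_{L^1(B_\varrho)}\lesssim\lambda$ for all shifts of length at most $\varrho$. We use three elementary facts.
\begin{enumerate}[(a)]
\item If $\Delta_hf\approx0$ for $h$ in each of a few fixed directions, then the same holds for $h$ in their span, by telescoping.
\item If $f$ takes values in $\{0,1\}$, then $|\Delta_hf|\le|\Delta_h\Delta_hf|$, because two consecutive increments cannot both be positive or both be negative.
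\item If $f$ takes values in $\{0,1\}$ and $\Delta_hf\approx0$ for $h$ in a subspace $V$, then $f\approx f'$ for a $V$-invariant $f'$ with values in $\{0,1\}$. To see this, average over $h$ and use Fubini's theorem to select a slice orthogonal to $V$.
\end{enumerate}

\step{Step 1: Derive the discrete wave equations and remove the austenite.}
Let $d\ne d'$ and $i=i(d,d')$. For fixed small $s,t$ and all $x\in B_{1/2}$ outside a set of measure $O(\lambda)$, the four points in (iii) lie in $G_d\cap G_{d'}\cap Z$. There the integer $\Delta_{sd}\Delta_{td'}(\chi_0+3\chi_i)$ has modulus at most $\frac12$, so it vanishes. Since $|\Delta_{sd}\Delta_{td'}\chi_0|\le2$, both summands vanish. Hence
\begin{equation}\label{eq:wave}
\Delta_{sd}\Delta_{td'}\chi_0\approx0,\qquad\Delta_{sd}\Delta_{td'}\chi_{i(d,d')}\approx0.
\end{equation}
As $-d$ is the sum of the other diagonals, we get $\Delta_{sd}\Delta_{sd}\chi_0\approx0$. By (b), (a) and (c), either $\chi_0\approx1$ or $\chi_0\approx0$. In the first case we are done. In the second we pass to a smaller ball and remove $\{\chi_0=1\}$ from $Z$.

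\step{Step 2: On each plane spanned by a pair $d,d'$ of index $i$, the function $\chi_i$ is almost invariant under $d$ or under $d'$.}
Let $d'',d'''$ be the other diagonals. We use the coordinates $x=sd+td'+\alpha d''$ with $(s,t,\alpha)\in J_0^3$, where $J_0=(-10\varrho,10\varrho)$ and $\varrho$ is universal and small compared with the radius of Step 1. For fixed $\alpha$, let $S$ be the set of $s$ with $\{s\}\times J_0\times\{\alpha\}\subset G_{d'}$, and let $T$ be the set of $t$ with $J_0\times\{t\}\times\{\alpha\}\subset G_d$. Let $Z_\alpha$ be the slice of $Z$. By (i), the quantity
\[
\lambda(\alpha):=|J_0\setminus S|+|J_0\setminus T|+|J_0^2\setminus Z_\alpha|
\]
satisfies $\int_{J_0}\lambda(\alpha)\intd\alpha\lesssim\lambda$. We claim that, outside a set of area $O(\lambda(\alpha))$, the slice of $\chi_i$ agrees with a function of $t$ alone or with a function of $s$ alone.

This is trivial unless $\lambda(\alpha)$ is small. In that case Chebyshev's inequality gives a point $(s_0,t_0)\in(S\times T)\cap Z_\alpha$ for which
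\[
S':=\{s\in S:(s,t_0)\in Z_\alpha\},\qquad T':=\{t\in T:(s_0,t)\in Z_\alpha\}
\]
fill $J_0$ up to measure $O(\lambda(\alpha))$. For \emph{every} $(s,t)\in S'\times T'$, assumptions (ii) and (iii) imply
\[
|m_i(s,t)-1+3q(s,t)|\le\tfrac4{10},\qquad q(s,t):=\chi_i(s,t_0)+\chi_i(s_0,t)-\chi_i(s_0,t_0).
\]
Since $-2\le m_i\le1$, the integer $q(s,t)$ is $0$ or $1$. Thus $\chi_i(s,t_0)$ and $\chi_i(s_0,t)$ cannot both differ from $\chi_i(s_0,t_0)$. It follows that $\chi_i(\cdot,t_0)$ is constant on $S'$ or $\chi_i(s_0,\cdot)$ is constant on $T'$. By (ii) we have $\chi_i=q$ on $(S'\times T')\cap Z_\alpha$, which proves the claim.

\step{Step 3: We have $\Delta_{ud}\chi_i\approx0$ or $\Delta_{ud'}\chi_i\approx0$.}
Let $J:=(-\varrho,\varrho)$. After possibly exchanging $d$ and $d'$, the first alternative of Step 2 holds for all $\alpha$ in a measurable set $A\subset J$ with $|A|\ge\varrho$. For $|u|\le\varrho$ and $f:=\Delta_{ud}\chi_i$ we then have
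\begin{equation}\label{eq:onA}
\int_{(3J)^2\times A}|f|\lesssim\lambda.
\end{equation}
Let $|v|\le\varrho/10$. The sets $A$, $A-v$ and $A-2v$ have total measure at least $3\varrho$ and lie in an interval of length $\frac{11}5\varrho$. So two of them overlap in measure at least $\varrho/4$. In other words, there is $v'\in\{v,2v\}$ such that $A':=A\cap(A-v')$ has $|A'|\ge\varrho/4$. By \eqref{eq:onA}, the function $f':=\Delta_{v'd''}f$ satisfies $\int_{(3J)^2\times A'}|f'|\lesssim\lambda$.

The diagonal $d'''$ has coordinates $(-1,-1,-1)$. For $x=(s,t,\alpha)\in J^3$ and $\alpha'\in A'$, the point $x':=x+(\alpha-\alpha')d'''$ therefore lies in $(3J)^2\times\{\alpha'\}$, and
\[
|f'(x)|\le|f'(x')|+|\Delta_{(\alpha-\alpha')d'''}f'(x)|.
\]
We average over $\alpha'\in A'$ and integrate over $x\in J^3$. The pair $d'',d'''$ has index $i$, so the last term contributes $O(\lambda)$ by \eqref{eq:wave}. Thus $\|f'\|_{L^1(J^3)}\lesssim\lambda$.

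In both cases $20v$ is a multiple of $v'$. By telescoping, we get for every $|a|\le2\varrho$
\[
\int_{J^3\cap(J^3-ad'')}|\Delta_{ad''}f|\lesssim\lambda.
\]
Comparing $f(s,t,\alpha)$ with $f(s,t,\alpha')$, averaging over $\alpha'\in A$ and using \eqref{eq:onA}, we conclude that $\|f\|_{L^1(J^3)}\lesssim\lambda$.

\step{Step 4: Conclusion.}
We apply Step 3 to both pairs of index $i$. This selects one diagonal from each pair, and the two selected diagonals form a pair of a different index. By (a) there is a normal $n_i\in N\setminus N_i$ with
\begin{equation}\label{eq:1d}
\Delta_h\chi_i\approx0\qquad\text{for }h\perp n_i.
\end{equation}
The normals $n_1,n_2,n_3$ cannot all be equal, so one of them, say $n_3$, differs from both others. For $j=1,2$ choose $h_j\perp n_j$ with $h_j\cdot n_3=1$. By \eqref{eq:1d} and $\chi_3\approx1-\chi_1-\chi_2$,
\[
\Delta_{tn_3}\Delta_{tn_3}\chi_3\approx\Delta_{th_1}\Delta_{th_2}\chi_3\approx0.
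\]
By (b), \eqref{eq:1d}, (a) and (c), either $\chi_3\approx1$ and we are done, or $\chi_3\approx0$. In the latter case $\chi_1\approx1-\chi_2$, so $\Delta_h\chi_1\approx0$ for $h\in n_1^\perp+n_2^\perp$. If $n_1\ne n_2$, then (c) shows that $\chi$ is close to a pure phase. If $n_1=n_2$, this normal lies in $N_3$, and (c) gives a simple partition $\bar\chi\approx\chi$ of the variants $1$ and $2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step}]
Denote the right-hand side of \eqref{eq:step} by $\lambda$. On $B_{1/2}$ let $y_\sigma:=\rho_\sigma*y$, $F:=Dy_\sigma$, $\theta:=\rho_\sigma*\chi$ and
\[
m_i:=\Big(\sum_j\theta_je_j\Big)_{ii}=1-\theta_0-3\theta_i\in[-2,1].
\]
We verify the hypotheses of Proposition \ref{prop:comb} on $B_{1/4}$, with exceptional sets of measure $O(\lambda)$. Since $\|\theta-\chi\|_{L^1(B_{1/2})}\lesssim\sigma|D\chi|(B_1)$, we may take for $Z$ the set on which (ii) holds.

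\step{Step 1: Fix a global rotation.}
We have $\dist(Dy,SO(3))\lesssim\delta g+\delta$. We apply (T2) and assume without loss of generality that $Q=I$ and that $y-\mathrm{id}$ has mean zero. Then
\[
|y(x)-x|\lesssim\int_{B_1}\frac{|A_1(x')|+|A_2(x')|}{|x-x'|^2}\intd x'.
\]
The kernel lies in $L^1(B_2)\cap L^{4/3}(B_2)$. By the inequalities of Young and H\"older, and after mollification, there is a continuous function $p\ge0$ on $B_{1/2}$ with
\begin{equation}\label{eq:position}
|y_\sigma-\mathrm{id}|\lesssim\delta(1+p),\qquad\|p\|_{L^2(B_{1/2})}\lesssim\|g\|_{L^2(B_1)}.
\end{equation}

\step{Step 2: Select the good lines.}
Let $\eps(x)^2:=\sigma^{-3}\int_{B_{5\sigma}(x)}g^2$ and $X(x):=\sigma^{-3}\Ex(B_{5\sigma}(x))$. For a universal $c\in(0,1)$ to be fixed below, call a line $l$ \emph{good} if it meets $B_{1/4}$ and
\[
\int_{l\cap B_{1/2}}\Big(\frac{\eps^2}{\sigma^2}+\frac{\delta X}\sigma+p^2\Big)\intd\mathcal H^1\le c^2.
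\]
Let $G_d$ be the part of $B_{1/4}$ covered by good lines parallel to $d$. The integrand has integral $O(\lambda)$ over $B_{1/2}$, so $|B_{1/4}\setminus G_d|\lesssim c^{-2}\lambda$.

Let $l$ be good and parallel to $d$, and let $x\in l\cap B_{1/3}$. Then
\[
\sigma^{-3}\int_{B_{4\sigma}(x)}g^2\intd x'\le\sigma^{-1}\int_{l\cap B_\sigma(x)}\eps^2\intd\mathcal H^1\le c^2.
\]
Hence Proposition \ref{prop:conservation} applies on $B_{4\sigma}(x)$ after rescaling. It shows that
\[
v_d:=\delta^{-1}(F^{-T}d-d)\qquad\text{satisfies}\qquad|\partial_dv_d|\lesssim\frac\eps\sigma+\frac{\delta X}\sigma\quad\text{on }l\cap B_{1/3}.
\]
By the Cauchy--Schwarz inequality, the oscillation of $v_d$ on $l\cap B_{1/3}$ is $O(c)$.

On $l\cap B_{1/3}$ there are two points at distance $\gtrsim1$ at which $p\lesssim1$. By \eqref{eq:position}, the mean of $Fd=\partial_dy_\sigma$ between them is $d+O(\delta)$. Since $|F^{-T}-F|\lesssim\delta$, the mean of $v_d$ is $O(1)$. Thus $|v_d|\lesssim1$ on $G_d$.

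\step{Step 3: Verify assumption (iii).}
Let $d\ne d'$ have index $i$. On $G_d\cap G_{d'}$ we compute $F^{-T}d\cdot F^{-T}d'$ in two ways. By Step 2 it equals
\[
d\cdot d'+\delta(d'\cdot v_d+d\cdot v_{d'})+O(\delta^2).
\]
By \eqref{eq:metric} and Remark \ref{rem:comb} it equals $d\cdot d'-4\delta m_i+O(c\delta+\delta^2)$. Therefore
\[
-4m_i=d'\cdot v_d+d\cdot v_{d'}+O(c+\delta)\qquad\text{on }G_d\cap G_{d'}.
\]
If the vertices of a parallelogram lie in this set, its sides lie on good lines. The oscillation bound of Step 2 then gives $|\Delta_{sd}\Delta_{td'}m_i|\lesssim c+\delta$. This is at most $\frac1{10}$ if $c$ and $\delta_0$ are small enough.
\end{proof}

\subsection{The limiting configurations}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
As $\Phi\le\eta^{2/3}$, the functions $g_n$ tend to zero in $L^2$. By (T1) and Poincar\'e's inequality we can choose $Q_n$ and $b_n$ such that $u_n:=\delta_n^{-1}(Q_n^Ty_n-\mathrm{id}-b_n)$ is bounded in $W^{1,2}$. We pass to weak limits. By \eqref{eq:CG},
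\[
\Big|e(u_n)-\sum_i\chi_{n,i}e_i\Big|\lesssim g_n+\delta_n(1+g_n^2+|Du_n|^2)\to0\quad\text{in }L^1,
\]
so $e(u)=\sum_i\theta_ie_i$.

Let $\Sigma$ be the closed set of probability vectors with $\theta_0=1$ or $\theta_0=\theta_1\theta_2\theta_3=0$. Averages of a simple partition lie in $\Sigma$. Hence the average $\chi_n^h(x)$ of $\chi_n$ over $B_{r_0h}(x)$ has distance $O(h^{-3}\Ex(B_{r_0h}(x)))$ from $\Sigma$. For fixed $h$ and $\eta_n\le h$, estimates \eqref{eq:scaling} and \eqref{eq:Gamma} give
\[
\int_{B_{1-h}}\dist(\chi_n^h,\Sigma)\intd x\le C\,\frac{\Phi(\eta_n,M\delta_n)}{\Phi(\eta_n/h,M\delta_n)}\le Ch^{2/3}
\]
with $C$ independent of $n$ and $h$. Here we used that all exponents of $\eta$ in $\Phi$ are at least $\frac23$. Letting first $n\to\infty$ and then $h\to0$ shows $\theta\in\Sigma$ almost everywhere. The last assertion is now \cite[Theorem 2.1]{Sim17}.
\end{proof}

\subsection{The constructions}\label{subsec:constr}

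\begin{proof}[Proof of Lemma \ref{lem:KM}]
First let $P=(0,1)^2$, $n=(1,0)$ and $\eta\le1$. Let $t:=\gamma/\sin\phi$. The sawtooth
\[
S_p(a):=\min_{k\in\Z}\big(|a-kp|-t(a-kp)\big)
\]
vanishes on $p\Z$ and satisfies $0\le S_p\le p/2$ and $S_p'+t\in\{\pm1\}$. Choose $p\sim\eta^{1/3}$ with $1/p\in\mathbb N$, let $p_i:=2^{-i}p$, and let $i_1\ge0$ be the first index with $p_i\ge3^{-i}$. Write $\tau:=\dist(z_2,\{0,1\})$. For $i<i_1$ and $3^{-i-1}\le\tau\le3^{-i}$ set
\[
f(z):=\min\big\{S_{p_i}(z_1),\ S_{p_i}(z_1-p_i/2)+b_i(\tau)\big\},\qquad s:=\partial_1f+t,
\]
where $b_i$ is affine with $b_i(3^{-i-1})=0$ and $b_i(3^{-i})=p_i$. This interpolates between $S_{p_{i+1}}$ and $S_{p_i}$. For $\tau\le3^{-i_1}$ set $f:=3^{i_1}\tau S_{p_{i_1}}(z_1)$ and $s:=1$. Let $\psi:=f\sin\phi$.

In the $i$-th layer $|\partial_2f|\lesssim p(3/2)^i\le1$. Its elastic energy is $O(p^2(3/4)^i)$ and its interfaces have length $O(p^{-1}(2/3)^i)$. In the last layer $|\nabla f|\lesssim1$, and its area is $O(3^{-i_1})=O(p^2)$. The total energy is $O(p^2+\eta/p)=O(\eta^{2/3})$.

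For general $P$ take a Whitney decomposition into dyadic squares with one side parallel to $n$. By convexity there are $O(\ell/a)$ squares of side $a$. In those with $a\ge\eta$ we use the rescaled construction, at cost $O(\eta^{2/3}a^{4/3})$ including the jumps on their boundaries. On the rest of $P$, which has area $O(\eta\ell)$, we set $\psi=0$ and $s=1$. Summing over the dyadic $a\le\ell$ gives the claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:layer}]
We call $z_2-z_1$ the \emph{height} of $z$.

\step{Step 1: Define $\xi$.}
Let $\beta_j:=\phi(1-\delta^{j/2})$ for $0\le j\le4$ and $\beta_5:=\phi$. Let
\[
\omega_j(z):=|z_2|\sin\beta_j-(1-\cos\beta_j)z_1+c_j,
\]
where $c_0=0$ and the other constants are determined by $\omega_j(-jL,0)=\omega_{j-1}(-jL,0)$. Then $\omega_0\equiv0$, and $\omega_j-\omega_{j-1}$ is a positive multiple of
\begin{equation}\label{eq:order}
|z_2|\cot\tfrac{\beta_j+\beta_{j-1}}2-z_1-jL,\qquad\text{where }0<\cot\tfrac{\beta_j+\beta_{j-1}}2\le\tfrac3\phi.
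\end{equation}
We set
\[
\xi(z):=z_1+\min_{k\in\Z}\ \max_{0\le j\le5}\ \omega_j\big(z-k(h,h)\big),
\]
so that $\xi(z+(h,h))=\xi(z)+h$. In the direction $(1,1)$, each $\omega_j$ is non-increasing for $z_2<0$ and non-decreasing for $z_2>0$. Hence in the strip $kh<z_2<(k+1)h$ only $k$ and $k+1$ matter in the minimum, and $\xi$ has $O(1)$ affine pieces there. On each piece
\[
n:=\nabla\xi=(\cos\beta,\sin\beta)\qquad\text{with }\beta=\pm\beta_j
\]
for some $j$, which we call its \emph{level}. Pieces with different angles $\beta,\beta'$ meet along segments of slope $\tan\frac{\beta+\beta'}2=O(\delta)$, which we call \emph{kinks}.

From \eqref{eq:order} and $3h/\phi+h\le L/2$ we read off two facts:
\begin{enumerate}[(A)]
\item Points of level $j\ge1$ have height at least $(j-\frac12)L$.
\item Points of height greater than $jL+h$ have level at least $j$.
\end{enumerate}
In particular $\xi=z_1$ at heights below $L/2$. At heights above $6L$ we have $\beta=\pm\phi$, with sign changes at $z_2\in h\Z$ and $z_2\in\frac h2(1+\tan\frac\phi2)+h\Z$.

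\step{Step 2: Define $\zeta$ by integration along the level lines of $\xi$.}
We call these lines \emph{fibers}. They have slope $O(\delta)$ with respect to the $z_2$-axis, so along them the height increases with $z_2$ at rate at least $\frac12$. We use $(\xi,z_2)$ as bi-Lipschitz coordinates and set
\[
f:=1-\frac{\cos\phi}{\cos\beta},\qquad\zeta:=z_2+\int_{z_2}^\infty f(\xi,z_2')\intd z_2',\qquad\alpha:=\partial_\xi\int_{z_2}^\infty f(\xi,z_2')\intd z_2'.
\]
Note that $0\le f\lesssim\delta(\phi-|\beta|)$, and that $\zeta(z+(h,h))=\zeta(z)+h$. Since $(0,1)=\cos\beta\,n^\perp+\sin\beta\,n$, we have
\[
\nabla\zeta=\frac{\cos\phi}{\cos\beta}\,(0,1)+\alpha n=\cos\phi\,n^\perp+\gamma n,\qquad\gamma:=\cos\phi\tan\beta+\alpha.
\]
At heights above $6L$ both $f$ and $\alpha$ vanish, which gives (ii).

The kinks across which $f$ jumps lie at heights in $[L/2,6L]$. They consist of $O(1)$ segments and their translates by $(h,h)\Z$. The value $\alpha(z)$ is a sum over those kinks which the fiber through $z$ crosses above $z$. Each contributes the jump of $f$ times its constant slope $\mathrm dz_2/\mathrm d\xi=O(\delta)$. Thus $\alpha$ is piecewise constant, and only jumps across kinks and across the fibers through their endpoints. These fibers correspond to $O(1)$ values of $\xi$ modulo $h$. We intersect $\{0<z_2-z_1<6L\}$ with a square grid of size $h$, and within each square extend all these segments to lines. This gives polygons as in (iii) on which $n$ and $\gamma$ are constant.

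\step{Step 3: We have $|\gamma|\le\sin\phi+O(\delta^4)$.}
A fiber crosses $O(L/h)=O(1/\delta)$ of the relevant kinks, each of slope $O(\delta)$. Hence $|\alpha(z)|$ is bounded by a constant times the supremum of $f$ on the fiber above $z$. In particular $|\alpha|\lesssim\delta^2$, which settles level $0$.

If $z$ has level $j\ge1$, then by (A) and (B) the fiber above $z$ has level at least $j-1$. So $|\alpha(z)|\lesssim\delta(\phi-\beta_{j-1})$. For $j\le4$ this equals $\delta^{1/2}(\phi-\beta_j)$, whereas
\[
\sin\phi-\cos\phi\tan\beta_j=\frac{\sin(\phi-\beta_j)}{\cos\beta_j}\gtrsim\phi-\beta_j.
\]
Thus $|\gamma|\le\sin\phi$ for small $\delta$. For $j=5$ we get $|\gamma|\le\sin\phi+O(\delta^4)$. Truncating $\gamma$ produces the error allowed in (iii).

\step{Step 4: Correct the boundary values.}
At heights below $L/2$ we have
\[
\zeta=z_2\cos\phi+(1-\cos\phi)z_1+\pi(z_1),\qquad\alpha=1-\cos\phi+\pi'(z_1),
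\]
with an $h$-periodic function $\pi$. There, each kink contributes to $\alpha$ a constant of size $O(\delta^3)$ times the indicator function of an interval. The sum of all $h\Z$-translates of such an indicator function has essential oscillation at most one. Since there are $O(1)$ kinks up to translation, $\pi'$ has oscillation $O(\delta^3)$. It has mean zero, so $|\pi'|\lesssim\delta^3$. After subtracting a constant from $\zeta$ we also have $|\pi|\lesssim\delta^3h$.

At heights in $[0,L/2]$ we now replace $\pi(z_1)$ by $\frac2L(z_2-z_1)\pi(z_1)$. This gives (i). As $h/L\lesssim\delta$, on each polygon $\nabla\zeta$ changes by a constant multiple of $n=(1,0)$ of size $O(\delta^3)$, plus an error $O(\delta^4)$. Since $|\gamma|\lesssim\delta^2$ in this region, (iii) remains true.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
In this proof constants may depend on $r$.

\step{Step 1: Reduce to the planar problem.}
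Let $\Theta=(\xi,\zeta):\R^2\to\R^2$ satisfy $\Theta(0)=0$ and $|D\Theta-I|\lesssim\delta$, so that it is bi-Lipschitz, and let $s:\R^2\to\{\pm1\}$. In coordinates $x=(x',x_3)$ with respect to the basis $(\nu_3^-,\nu_3^+,E_3)$, and with $\mu$ from \eqref{eq:planar}, set
\[
z(x):=\Theta^{-1}(x'\cos\phi),\qquad y(x):=(\mu z(x),e^\delta x_3),\qquad\chi_{1}:=\tfrac12(1+s\circ z),\quad\chi_2:=1-\chi_1.
\]
If a matrix $A$ has the rows \eqref{eq:wells}, then $\det A=\cos\phi$ and
\[
\mu^2\cos^2\phi\,(AA^T)^{-1}=\mu^2\begin{pmatrix}1&-s\sin\phi\\-s\sin\phi&1\end{pmatrix}.
\]
By \eqref{eq:planar}, $D\Theta=A$ therefore implies $Dy\in SO(3)U_\chi$. Denoting the set of these matrices by $W_s$, we conclude that
\[
\E_{\delta,\eta}(y,\chi)\lesssim\delta^{-2}\int_{(-2,2)^2}\dist^2(D\Theta,W_s)\intd z+\eta|Ds|\big((-2,2)^2\big).
\]
In both examples below each of the two variants fills a fixed fraction of $B_r$. To bound the excess from below it thus suffices to compare $s$ with functions of $\xi$ alone and of $\zeta$ alone, on the square $|\xi|,|\zeta|<r/2$.

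\step{Step 2: The range $\delta^{13}\le\eta\le\delta^9$.}
Let $h:=(\eta\delta^3)^{1/4}$, so that $\eta\le h\le\delta^3$ and $L\lesssim\delta^2$. Take $\Theta$ from Lemma \ref{lem:layer}. On each polygon add to $\zeta$ the function $\psi$ of Lemma \ref{lem:KM}, which also provides $s$. Extend to $\{z_2<z_1\}$ by
\[
(\xi,\zeta,s)(z_1,z_2):=(\zeta,\xi,s)(z_2,z_1).
\]
The extension of $\Theta$ is continuous by (i). The set $W_s$ consists of the matrices with positive determinant whose rows are unit vectors with scalar product $s\sin\phi$. It is invariant under exchanging both rows and columns, so the reflection preserves the energy. As there are $O(L/h^2)$ polygons in $(-2,2)^2$,
\[
\E_{\delta,\eta}(y,\chi)\lesssim\frac\eta h+\frac h\delta\Big(\Big(\frac\eta h\Big)^{2/3}+\delta^6\Big)\lesssim\Big(\frac\eta\delta\Big)^{3/4}.
\]
In the last step we used $(\eta/h)^{2/3}=(\eta/\delta)^{1/2}\ge\delta^6$.

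On a square of side $\gtrsim1$ above the layer, $s$ is an $h$-periodic function of $\zeta$ with mean $O(\delta)$. It is thus at $L^1$-distance $\gtrsim1$ from all functions of $\xi$. By symmetry it is also far from all functions of $\zeta$. Hence $\Ex(B_r)\gtrsim1$.

\step{Step 3: The range $\delta^9\le\eta\le1$.}
We may assume that $\eta$ is below a small constant $\eta_1$, since for larger $\eta$ the example for $\eta_1$ has energy $O(1)$. Define $\beta$ by $\tan\beta=\frac12\tan\phi$ and let
\[
\xi:=z_1\cos\beta+|z_2|\sin\beta,\qquad\zeta:=\frac{\cos\phi}{\cos\beta}\,z_2+\tfrac12|\xi|\sin\phi.
\]
With $n=\nabla\xi$ we have $\nabla\zeta=\cos\phi\,n^\perp+\gamma n$, where $\gamma=\frac12\sin\phi\,(\sgn z_2+\sgn\xi)$. In the two sectors where the signs agree, \eqref{eq:wells} holds with $s=\sgn\xi$. In the other two $\gamma=0$, and we apply Lemma \ref{lem:KM} to their intersections with $(-2,2)^2$. The energy is $O(\eta^{2/3})$.

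The images of the sectors differ from the four quadrants by sets of area $O(\delta)$. Suppose that $s$ were close to a function of $\xi$ alone or of $\zeta$ alone. The two pure sectors would force this function to be close to $\sgn\xi$ or $\sgn\zeta$, respectively. So $s$ would be almost constant on each mixed sector within $\{|z|<r/4\}$. However, this set contains a Whitney square $P'$ of side $\gtrsim1$. As $\psi$ vanishes on $\partial P'$, we have
\[
\Big|\int_{P'}s\intd z\Big|=\Big|\int_{P'}\Big(s-\frac{\partial_n\psi}{\sin\phi}\Big)\intd z\Big|\lesssim\eta^{1/3},
\]
which is a contradiction for small $\eta_1$. Hence $\Ex(B_r)\gtrsim1$.
\end{proof}

\end{document}
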